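\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\usepackage{hyperref}

\numberwithin{equation}{section}

\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cI}{\mathcal I}
\newcommand{\cR}{\mathcal R}
\newcommand{\cE}{\mathcal E}
\newcommand{\cO}{\mathcal O}
\newcommand{\cX}{\mathcal X}
\newcommand{\Sm}{\mathcal N^+}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\dn}{\operatorname{dn}}
\newcommand{\dist}{\operatorname{dist}}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\norm}[1]{\lVert #1\rVert}

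\begin{document}

\title{Scattering for the BCS equations\\ and the few spin conjecture}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine the long time behaviour of the time dependent BCS equations with
a bounded continuous band of energies. We prove that every solution with datum
in $L^p$, $p>1$, of any size, scatters to a reflectionless solution. The limit
is classified by the perturbative determinant of a rank two perturbation of a
multiplication operator. If the inner factor of this determinant is a Blaschke
product of finite degree $m$, as happens for all piecewise analytic data, the
order parameter is asymptotic to that of a system of $m$ spins. This proves,
for such data, the few spin conjecture of Yuzbashyan and coauthors. We also
show that the order parameter tends to zero if and only if the determinant is
a square, and we derive the three dynamical phases which follow a sudden
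change of the coupling.
\end{abstract}

\section{Introduction}

Let $\cI=[-D,D]$, let $\mathfrak h$ be the space of the traceless Hermitian
$2\times2$ matrices and put $\sigma_3=\operatorname{diag}(1,-1)$. Given $g>0$,
consider the time dependent Bardeen-Cooper-Schrieffer (BCS) equations
\begin{equation}\label{BCS}
i\partial_tS(\eps,t)=[H(\eps,t),S(\eps,t)],\qquad
\Delta(t):=-g\int_{\cI}S_{12}(\eps,t)\dd\eps,
\end{equation}
for an unknown $S:\cI\times\R\to\mathfrak h$, where
\begin{equation}\label{H}
H(\lambda,t):=\begin{pmatrix}\lambda&\Delta(t)\\
\overline{\Delta(t)}&-\lambda\end{pmatrix}.
\end{equation}
They form a Hamiltonian system with energy
$\int_\cI\eps\Tr(\sigma_3S)\dd\eps-|\Delta|^2/g$, and describe a homogeneous
superconductor in the absence of collisions. The matrix $S(\eps,t)$ is
Anderson's pseudospin \cite{And} at energy $\eps$, multiplied by the density
of states, and $\Delta$ is the order parameter.

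The question of the behaviour of $\Delta(t)$ for large $t$ goes back to Volkov
and Kogan \cite{VK}, who linearized \eqref{BCS} at the ground state and found
a relaxation similar to Landau damping. Far from equilibrium there are instead
undamped oscillations \cite{BLS}. If the integral in \eqref{BCS} is replaced
by a sum over finitely many spins, the system is integrable, and it was solved
in \cite{YAKE}. Building on this solution, Yuzbashyan, Tsyplyatyev and
Altshuler \cite{YTA} proposed a rule for the continuum, which was developed in
\cite{YDGF} and which we call the \emph{few spin conjecture}. The dynamics
preserves an analytic function $P(\lambda)$, and the rule says that, if $P$
has $m$ pairs of nonreal roots, then $\Delta(t)$ approaches the order
parameter of a solution with only $m$ spins.

This rule underlies the prediction of three dynamical phases \cite{BL,YD}, in
which $|\Delta|$ respectively vanishes, tends to a positive constant, and
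oscillates forever. They have been observed in a cavity simulator
\cite{Young}. The conjecture is supported by a formal continuum limit, by
linearization and by numerical simulations. On the rigorous side, Frank,
Hainzl, Schlein and Seiringer \cite{FHSS} proved, for the translation
invariant Bogoliubov-de Gennes equation, that the order parameter does not
decay for certain states close to thermal equilibrium near the critical
temperature. We are not aware of a proof of the conjecture, nor of a rigorous
description of the asymptotics of \eqref{BCS} for large data.

Our main result is that
\begin{center}
{\it every solution of the} BCS {\it equations scatters to a reflectionless
solution; if the inner factor of $P$ is a Blaschke product of degree $m$, the
latter is an $m$ spin solution.}
\end{center}
The first statement requires neither smallness nor regularity of the datum.
The hypothesis of the second one holds, for some finite $m$, for every
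piecewise analytic datum. Multiple roots and real zeros of $P$ are allowed.
For an arbitrary datum and almost every $g$, the hypothesis just means that
there are $m$ pairs of roots. The convergence is to a single trajectory,
phases included. We also characterize the data for which $\Delta(t)\to0$, and
we prove the phase diagram of \cite{BL,YD} for a flat band of any width.

\smallskip

Our starting point is the work of Bambusi, Haus, Marrocco and Procesi
\cite{BHMP} on the Kirchhoff-Pohozaev equation, another system whose modes
interact through a single scalar. They recognize its generating function, a
$2\times2$ determinant of Cauchy transforms, as the perturbative determinant
of a finite rank perturbation of the linear operator, and exploit its product
representation. The function $P$ has the same structure. Here, however, the
unperturbed spectrum is continuous and the perturbation is not self-adjoint,
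so the product representation is replaced by the inner-outer factorization.
Only the inner factor is seen by the asymptotic order parameter.

The proof has three steps. First we construct a harmonic function $h$ on the
Riemann surface of $\sqrt P$, and we show by the maximum principle that the
eigenvectors of the Lax matrix grow at most like $e^{th}$. Then we prove that
just above almost every real point one of the two eigenvectors decays, and
that this gives weak convergence on the real axis. Finally we remove the
decaying part of the Lax matrix by a spectral factorization, and show that the
conjugating matrix tends to the identity.

Several ingredients have antecedents. The Lax matrix is that of \cite{YAKE}.
For self-adjoint operators, the fact that absolutely continuous spectrum
forces reflectionless limits is due to Breimesser and Pearson \cite{BP} and to
Remling \cite{Rem}; their arguments use Herglotz functions, which are not
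available here. The choice of a triangular factor according to a sign, and the
role of $h$, are modelled on the nonlinear steepest descent method
\cite{DZ,DVZ}. The passage from weak to strong convergence is familiar from
Szeg\H o asymptotics, see \cite{PY}.

\section{Main results}

\subsection{Preliminaries and perturbative determinant}

We fix $1<p<\infty$ and take as phase space $\cX:=L^p(\cI,\mathfrak h)$.
Matrices are endowed with the operator norm, and $\Im A:=(A-A^*)/2i$. We write
$\C_+$ for the upper half plane and, for $\lambda\in\C_+$, we put
$y:=\Im\lambda$. The values on $\R$ of a function defined in $\C_+$ are its
limits from above. We denote by $\Sm$ the Smirnov class of $\C_+$. The facts
of function theory that we use are stated in Appendix \ref{app}, and are
quoted as (F1)--(F5).

The vector field of \eqref{BCS} is a bounded polynomial on $\cX$, so every
$S_0\in\cX$ gives rise to a unique local solution. Define its \emph{transfer
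matrix} by
\begin{equation}\label{U}
i\partial_tU(\lambda,t)=H(\lambda,t)U(\lambda,t),\qquad U(\lambda,0)=I .
\end{equation}
It is entire in $\lambda$ and satisfies
\begin{equation}\label{Uprop}
\det U=1,\qquad U(\bar\lambda,t)^*U(\lambda,t)=I,\qquad
\norm{U(\lambda,t)}\le e^{|t\Im\lambda|}.
\end{equation}
In particular $U\in SU(2)$ for real $\lambda$. Since
$S(\eps,t)=U(\eps,t)S_0(\eps)U(\eps,t)^{-1}$, the norm $\norm{S(\eps,t)}$ does
not depend on $t$. Hence the solution is global, and $\Delta$, $\dot\Delta$
are bounded.

For $\lambda\in\C\setminus\cI$ introduce the \emph{Lax matrix} and the
function $P$:
\begin{equation}\label{L}
L(\lambda,t):=\sigma_3+g\int_\cI\frac{S(\eps,t)}{\eps-\lambda}\dd\eps,\qquad
P(\lambda):=-\det L(\lambda,t).
\end{equation}
We put $L_0:=L(\cdot,0)$. As $L$ is traceless, $L^2=PI$. We recall in Lemma
\ref{lax} why $P$ is independent of $t$. If $M$ is the operator of rank at
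most two on $L^p(\cI,\C^2)$ given by $Mf:=gS\sigma_3\int_\cI f$, then
\[
P(\lambda)=\det\bigl(I+M(\eps-\lambda)^{-1}\bigr),
\]
so $P$ is the perturbative determinant of $\eps+M$ with respect to the
multiplication by $\eps$. By (F2) we have $L-\sigma_3\in H^p(\C_+)$. Thus
$P\in\Sm$, and $P(\infty)=1$. By \emph{roots} of $P$ we always mean its zeros
in $\C_+$, repeated according to multiplicity.

\subsection{Scattering and the few spin conjecture}

\begin{definition}
A state $S\in\cX$ is \emph{reflectionless} if its Lax matrix $L(x)$ is normal
for almost every $x\in\R$.
\end{definition}

Since $\Im L(x)=\pi gS(x)$, this means that every spin commutes with the
Hermitian part of $L(x)$. By Lemma \ref{lax} the property is preserved by the
flow.

\begin{theorem}[\textbf{Scattering}]\label{scattering}
Let $S$ be the solution of \eqref{BCS} with datum $S_0\in\cX$. There exist a
reflectionless solution $\tilde S$ with the same determinant $P$ and with
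$\norm{\tilde S(\eps,t)}\le\norm{S_0(\eps)}$, and a measurable map
$\Omega:\cI\to SU(2)$, such that, as $t\to+\infty$,
\begin{gather}
\Delta(t)-\tilde\Delta(t)\to0,\qquad
S(t)-\tilde S(t)\rightharpoonup0\quad\text{weakly in }L^p,\label{weak}\\
\bigl\lVert S(t)-\tilde U(t)\,\Omega S_0\Omega^{-1}\,\tilde U(t)^{-1}
\bigr\rVert_{L^p}\to0 .\label{strong}
\end{gather}
Here $\tilde\Delta$ and $\tilde U$ are the order parameter and the transfer
matrix of $\tilde S$.
\end{theorem}

To identify $\tilde S$ we use the factorization of $P$.

\begin{definition}
The datum $S_0$ is of \emph{finite type $m$} if the inner factor of $P$ is a
Blaschke product of degree $m$, that is, if $P$ has exactly $m$ roots
$\lambda_1,\dots,\lambda_m$ and no singular inner factor. In this case we put
$R(\lambda):=\prod_{j=1}^m(\lambda-\lambda_j)(\lambda-\bar\lambda_j)$.
\end{definition}

\begin{theorem}[\textbf{Few spin asymptotics}]\label{fewspin}
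Let $S_0\in\cX$ be of finite type $m$, and let $\eps_1,\dots,\eps_m$ be any
distinct real numbers. Then the function $\tilde\Delta$ of Theorem
\ref{scattering} is the order parameter of a solution
$S_1,\dots,S_m:\R\to\mathfrak h$ of the $m$ spin system
\begin{equation}\label{mspin}
i\dot S_k=[\tilde H(\eps_k,t),S_k],\qquad
\tilde\Delta=-g\sum_{k=1}^m(S_k)_{12},
\end{equation}
where $\tilde H$ is given by \eqref{H} with $\tilde\Delta$ in place of
$\Delta$. This solution satisfies
\begin{equation}\label{curve}
-\det\Bigl(\sigma_3+g\sum_{k=1}^m\frac{S_k}{\eps_k-\lambda}\Bigr)
=\frac{R(\lambda)}{\prod_k(\lambda-\eps_k)^2}.
\end{equation}
In particular $\Delta(t)\to0$ if $m=0$. If $m=1$ and $\lambda_1=\mu+i\eta$,
there exists $\vartheta\in\R$ such that
$e^{2i\mu t}\Delta(t)\to\eta e^{i\vartheta}$.
\end{theorem}

\begin{proposition}\label{type}
(i) Assume that $\cI$ is a finite union of closed intervals, in the interior
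of each of which $S_0$ agrees with a function analytic near that closed
interval. Then $S_0$ is of finite type for every $g>0$.

(ii) Let $S_0\in\cX$ be arbitrary. For almost every $g>0$ the function $P$ has
no singular inner factor.
\end{proposition}

The decay of the order parameter can be characterized with no assumption on
the inner factor.

\begin{theorem}\label{decay}
Let $S_0\in\cX$. Then $\Delta(t)\to0$ as $t\to+\infty$ if and only if every
root of $P$ has even multiplicity. In this case $\Delta\in L^2(0,\infty)$.
\end{theorem}

\begin{remark}
If $P$ has a singular inner factor, or infinitely many roots, Theorems
\ref{scattering} and \ref{decay} still apply, but we do not classify
$\tilde S$. We also do not treat unbounded bands, and we do not prove the rate
$t^{-1/2}$ predicted in \cite{VK,YTA}, which needs regularity of the datum.
\end{remark}

\subsection{The three dynamical phases}

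Let $\Delta_0>0$ and $E(\eps):=(\eps^2+\Delta_0^2)^{1/2}$. For a density of
states equal to one, the ground state with gap $\Delta_0$ and the coupling
$g_0$ at which it is stationary are
\begin{equation}\label{ground}
S_0(\eps)=-\frac1{2E(\eps)}
\begin{pmatrix}\eps&\Delta_0\\ \Delta_0&-\eps\end{pmatrix},\qquad
\frac1{g_0}=\int_\cI\frac{\dd\eps}{2E(\eps)} .
\end{equation}
We let this state evolve with a coupling $g>0$, put $\beta:=1/g_0-1/g$, and
consider the two equations
\begin{equation}\label{eta}
\eta_\pm(\eta_\pm\pm\Delta_0)\int_\cI
\frac{\dd\eps}{2E(\eps)(\eps^2+\eta_\pm^2)}=\beta .
\end{equation}

\begin{corollary}\label{phases}
If $\beta>\pm\pi/2$, the corresponding equation \eqref{eta} has a unique
solution $\eta_\pm>0$. As $t\to+\infty$, the solution with datum
\eqref{ground} behaves as follows, for suitable $\vartheta,t_0\in\R$.
\begin{itemize}
\item[I.] If $\beta<-\pi/2$, then $\Delta(t)\to0$.
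\item[II.] If $|\beta|<\pi/2$, then $\Delta(t)\to\eta_-e^{i\vartheta}$.
\item[III.] If $\beta>\pi/2$, then
$\Delta(t)-e^{i\vartheta}\alpha\dn(\alpha(t-t_0),k)\to0$, where
$\alpha=\eta_++\eta_-$ and $k=2\sqrt{\eta_+\eta_-}/\alpha\in(0,1)$.
\end{itemize}
\end{corollary}

For a wide band $e^\beta$ is close to the ratio of the equilibrium gaps at $g$
and $g_0$, so one recovers the thresholds $e^{\pm\pi/2}$ of \cite{BL,YD}.

\section{The Lax equation and the growth of the eigenvectors}\label{growth}

\begin{lemma}\label{lax}
One has $i\partial_tL=[H,L]$. Hence $L(\lambda,t)=UL_0U^{-1}$, and $P$ is
independent of $t$.
\end{lemma}

\begin{proof}
Put $Q:=H(0,t)$. Using $H(\lambda)=H(\eps)-(\eps-\lambda)\sigma_3$ we get
\[
[H(\lambda),L]=[Q,\sigma_3]+i\partial_tL-g\int_\cI[\sigma_3,S]\dd\eps .
\]
The off-diagonal part of $-g\int S$ is $Q$, so the last term equals
$[\sigma_3,Q]$ and cancels the first.
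\end{proof}

Fix $\Lambda>D$ so large that $\norm{L(\lambda,t)-\sigma_3}\le1/10$ for
$|\lambda|\ge\Lambda$ and all $t$. In this region the eigenvalues of $L$ are
$\pm\rho_0(\lambda)$, where $\rho_0$ is the branch of $\sqrt P$ with
$|\rho_0-1|\le1/10$.

\begin{lemma}\label{large}
Let $|\lambda|\ge\Lambda$, let $L_0\psi(0)=-\rho_0\psi(0)$ and put
$\psi(t):=U(\lambda,t)\psi(0)$. Then
\begin{equation}\label{psi}
\psi_1=w\psi_2,\qquad
\psi_2(t)=\psi_2(0)\exp\Bigl(i\lambda t-i\int_0^t\bar\Delta\,w\dd s\Bigr),
\end{equation}
where $w:=-L_{12}/(\rho_0+L_{11})$. One has $|w|\le1$ and
$w=-\Delta/2\lambda+O(\lambda^{-2})$, uniformly in $t$.
\end{lemma}

\begin{proof}
By Lemma \ref{lax}, $L(\lambda,t)\psi(t)=-\rho_0\psi(t)$. The first row of
this identity is $\psi_1=w\psi_2$. The second row of \eqref{U} then reads
$i\dot\psi_2=(-\lambda+\bar\Delta w)\psi_2$. The properties of $w$ follow from
the choice of $\Lambda$ and from $L_{12}=\Delta/\lambda+O(\lambda^{-2})$.
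\end{proof}

Let $\cR$ be the Riemann surface of $\rho=\sqrt P$ over $\C_+$. It is a two
sheeted covering, branched at the roots of odd multiplicity, and it is
disconnected if there are none. For a function $v$ on $\cR$ we denote by
$v^\sharp$ its composition with the exchange of the sheets. The part of $\cR$
over $\{|\lambda|\ge\Lambda\}$ consists of two pieces $\cE_\pm$, on which
$\rho=\pm\rho_0$.

\begin{lemma}\label{hlemma}
There exists a harmonic function $h$ on $\cR$ such that
\begin{equation}\label{h}
h^\sharp=-h,\qquad |h|\le y\ \text{ on }\cR,\qquad
h\ge y-2\Lambda\ \text{ on }\cE_+ .
\end{equation}
\end{lemma}

\begin{proof}
Define $v:=\Im(\lambda+\Lambda^2/\lambda)=y(1-\Lambda^2/|\lambda|^2)$ on
$\cE_+$ and $v:=0$ elsewhere. This function is continuous, nonnegative and
harmonic where it is positive, so it is subharmonic. The function $y-v^\sharp$
is a superharmonic majorant of $v$. Therefore the least harmonic majorant
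$\hat v$ of $v$ exists, and $0\le v\le\hat v\le y-v^\sharp\le y$. Put
$h:=\hat v-\hat v^\sharp$. The first two properties are clear, and on $\cE_+$
we have $h\ge v-(y-v)\ge y-2\Lambda$.
\end{proof}

Let $o_1$ be an outer function with $|o_1|=1+2\norm{L_0}$ on $\R$. Since
$\rho$ is an eigenvalue of $L_0$, (F2) gives
\begin{equation}\label{o1}
\norm{\rho+L_0}\le2\norm{L_0}\le|o_1|\qquad\text{on }\cR .
\end{equation}
The columns of $\rho+L_0$ lie in the eigenspace of $L_0$ with eigenvalue
$\rho$. The next estimate, whose constant does not depend on time, is the
basis of the paper.

\begin{proposition}\label{key}
For all $t\ge0$ one has, on $\cR$,
\begin{equation}\label{keyest}
\norm{U(\lambda,t)(\rho+L_0)}\le|o_1|\,e^{th}.
\end{equation}
\end{proposition}

\begin{proof}
Fix $t$. The function $u:=\log\norm{U(\rho+L_0)}-\log|o_1|-th$ is subharmonic
on $\cR$. By \eqref{Uprop} and \eqref{o1} we have $u\le t(y-h)$. Thus
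$u\le2ty$ everywhere, and $u\le2\Lambda t$ on $\cE_+$. On $\cE_-$, Lemma
\ref{large} applies to every vector in the range of $\rho+L_0$, and gives
\[
u\le\log\sqrt2+t\sup|\Delta|-t(y+h)\le\log\sqrt2+t\sup|\Delta| .
\]
So $u$ is bounded from above. The projection $\cR\to\C_+$ is proper. Hence,
for $\delta>0$, the subharmonic function $u-\delta\log|\lambda+i|$ has
nonpositive upper limit along every sequence leaving all the compact subsets
of $\cR$. By the maximum principle it is nonpositive. Now let $\delta\to0$.
\end{proof}

\section{From the upper half plane to the real axis}\label{axis}

By \eqref{h}, $|h|$ is a function of $\lambda$ alone and vanishes at the
branch points. Consider the open set
\[
\cO:=\{\lambda\in\C_+:\ |h|\neq0\}.
\]
The projection maps $\{h>0\}\subset\cR$ biholomorphically onto $\cO$. We use
it to regard $h>0$ and $\rho$ as single valued functions on $\cO$. With this
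convention, \eqref{keyest} on the other sheet becomes
\begin{equation}\label{decayO}
\norm{U(\lambda,t)(\rho-L_0)}\le|o_1|\,e^{-th},\qquad\lambda\in\cO,\quad t\ge0.
\end{equation}
We now show that $\cO$ reaches almost all of the real axis. Denote
\[
\Gamma_a^\delta(x):=\{\xi+iy:\ |\xi-x|<ay,\ y<\delta\}.
\]

\begin{lemma}\label{cones}
For almost every $x\in\R$ there exists $\delta>0$ with
$\Gamma_1^\delta(x)\subset\cO$.
\end{lemma}

\begin{proof}
The function $f:=(\partial_\lambda h)^2$, defined on $\cR$, is invariant under
the exchange of the sheets. It is holomorphic away from the branch points. At
a branch point $\lambda_*$, in the coordinate $\zeta=\sqrt{\lambda-\lambda_*}$,
one has $\partial_\lambda h=\partial_\zeta h/2\zeta$. So $f$ is a meromorphic
function on $\C_+$. It is not identically zero, because by \eqref{h} $h$ is
not constant on $\cE_+$.

By (F1), at almost every $x$ the function $P$ has a nonzero nontangential
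limit. For such an $x$ and for every $a$, the cone $\Gamma_{2a}^\delta(x)$
contains no roots if $\delta$ is small, so $h$ has two harmonic branches in
it. A point of $\Gamma_a^{\delta/2}(x)$ is the centre of a disc of radius
$c_ay$ contained in $\Gamma_{2a}^\delta(x)$. The bound $|h|\le y$ and the
interior gradient estimate then show that $f$ is bounded in
$\Gamma_a^{\delta/2}(x)$. By (F4), $f$ has a finite and nonzero nontangential
limit at almost every $x$.

At such a point fix one branch of $h$. Its gradient has a nontangential limit
$(b_1,b_2)\neq0$. Integrating along segments starting from $x$ we get, in each
cone,
\[
h(\xi+iy)=b_1(\xi-x)+b_2y+o(y).
\]
Since $|h|\le y$ and the aperture is arbitrary, $b_1=0$. Hence $b_2\ne0$, and
$h$ does not vanish in $\Gamma_1^\delta(x)$ for small $\delta$.
\end{proof}

In particular, for almost every $x$ the function $\rho$ on $\cO$ has a
vertical limit $\rho(x)$, and $\rho(x)^2=P(x)\neq0$.

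\begin{lemma}\label{weaklemma}
Let $f_n$ be holomorphic functions on $\cO$ having vertical limits almost
everywhere on $\R$. If $|f_n|\le1$ and $f_n\to0$ pointwise in $\cO$, then
$f_n\to0$ weak-$*$ in $L^\infty(\R)$.
\end{lemma}

\begin{proof}
The set $C_\delta:=\{x:\Gamma_1^{3\delta}(x)\subset\cO\}$ is closed. Put
$d(\xi):=\dist(\xi,C_\delta)$, and let $J$ be an interval of length $\delta$
which meets $C_\delta$. Then $d\le\delta$ on $J$, and
\[
\{\xi+iy:\ \xi\in J,\ d(\xi)<y<3\delta\}\subset\cO .
\]
For $[a,b]\subset J$ apply Cauchy's theorem to the region $a\le\xi\le b$,
$d(\xi)+s\le y\le2\delta$, and let $s\downarrow0$. We find that
\[
\int_a^bf_n(\xi+id(\xi))\,(1+id'(\xi))\dd\xi
\]
equals the integral of $f_n$ along the other three sides, which tends to zero
by dominated convergence. The integrands above are uniformly bounded and
$[a,b]$ is arbitrary, so they tend to zero weak-$*$ in $L^\infty(J)$. Almost
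everywhere on $C_\delta$ one has $d=d'=0$. Thus $f_n\to0$ weak-$*$ on
$J\cap C_\delta$. By Lemma \ref{cones}, countably many such sets cover $\R$ up
to a null set. As $|f_n|\le1$, the conclusion follows.
\end{proof}

\section{Proof of the scattering result}\label{proofscatt}

We first construct $\tilde S$. For almost every real $x$ let
\[
\Pi:=\frac{\rho-L_0}{2\rho}
\]
be the spectral projector of $L_0(x)$ for the eigenvalue $-\rho(x)$, and let
$\hat\Pi$ be the orthogonal projector with the same range. Define
\[
N:=\Pi-\hat\Pi,\qquad T:=I+N .
\]
In an orthonormal basis whose first vector spans the range of $\Pi$,
\[
\Pi=\begin{pmatrix}1&b\\0&0\end{pmatrix},\qquad
N=\begin{pmatrix}0&b\\0&0\end{pmatrix},\qquad
|b|\le\frac{\norm{L_0}}{2|P|^{1/2}} .
\]
Therefore $\det T=1$ and
\begin{equation}\label{T}
T^{-1}=I-N,\qquad N=\Pi N(I-\Pi),\qquad TL_0T^{-1}=\rho\,(I-2\hat\Pi).
\end{equation}
Outside $\cI$ the matrix $L_0(x)$ is Hermitian, so there $\rho$ is real and
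$T=I$. By (F1) and the bound on $b$, the function
$\log\norm T=\log\norm{T^{-1}}\ge0$ is integrable. Let $o_2$ be an outer
function with $|o_2|=\norm T$ on $\R$. By the Poisson formula,
\begin{equation}\label{o2}
0\le\log|o_2(\lambda)|\le C/\dist(\lambda,\cI).
\end{equation}
In the following $\hat\C$ is the Riemann sphere.

\begin{lemma}\label{G0}
There exists a holomorphic map $G_0:\hat\C\setminus\cI\to SL(2,\C)$, whose
restriction to $\C_+$ is in $\Sm$, such that
\[
G_0(\infty)=I,\qquad G_0(\bar\lambda)^*G_0(\lambda)=I,\qquad
\Omega:=G_0T^{-1}\in SU(2)\ \text{ a.e. on }\R .
\]
Moreover $G_0L_0G_0^{-1}$ is the Lax matrix of a reflectionless state
$\tilde S_0\in\cX$, and $\norm{\tilde S_0(\eps)}\le\norm{S_0(\eps)}$.
\end{lemma}

\begin{proof}
By (F5) there is $G_0$ with $G_0^{\pm1}\in\Sm$ and $G_0^*G_0=T^*T$ on $\R$.
Its determinant is outer and has modulus one on $\R$, so it is constant. By
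(F2), $\norm{G_0^{\pm1}}\le|o_2|$. Put
$G_0(\lambda):=(G_0(\bar\lambda)^*)^{-1}$ in the lower half plane. Since $G_0$
is unitary on $\R\setminus\cI$, \eqref{o2} and (F3) show that the extension is
holomorphic in $\C\setminus\cI$ and bounded near infinity. The matrix
$G_0(\infty)$ is unitary. Multiplying $G_0$ on the left by its inverse we get
$G_0(\infty)=I$, and hence $\det G_0=1$. The identity $G_0^*G_0=T^*T$ says
that $\Omega$ is unitary.

The matrix $\tilde L_0:=G_0L_0G_0^{-1}$ is in $\Sm$, and by \eqref{T}
\[
\tilde L_0=\rho\,\Omega(I-2\hat\Pi)\Omega^{-1}\qquad\text{a.e. on }\R .
\]
This is a normal matrix of norm $|\rho|\le\norm{L_0}\in L^p_{loc}$. Moreover
$\tilde L_0-\sigma_3=O(1/\lambda)$ at infinity. By (F2), $\tilde L_0-\sigma_3$
is in $H^p$, and $\tilde L_0$ has the form \eqref{L} with
\[
\tilde S_0:=\frac{\Im\tilde L_0}{\pi g}
=\frac{\Im\rho}{\pi g}\,\Omega(I-2\hat\Pi)\Omega^{-1}.
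\]
This function takes values in $\mathfrak h$ and vanishes outside $\cI$.
Testing $L_0(x)$ on a unit eigenvector gives
$|\Im\rho|\le\norm{\Im L_0}=\pi g\norm{S_0}$.
\end{proof}

Let $\tilde S$ be the solution with datum $\tilde S_0$, and mark with a tilde
the objects associated with it. Its determinant is $P$. Define
\begin{equation}\label{G}
G(\lambda,t):=\tilde U(\lambda,t)\,G_0(\lambda)\,U(\lambda,t)^{-1},\qquad
\lambda\in\C\setminus\cI .
\end{equation}
By Lemma \ref{lax} and \eqref{Uprop},
\begin{equation}\label{Gprop}
\tilde LG=GL,\qquad\det G=1,\qquad G(\bar\lambda,t)^*G(\lambda,t)=I .
\end{equation}
The two transfer matrices in \eqref{G} grow exponentially off the real axis,
but their growth cancels.

\begin{lemma}\label{Gbound}
For every $t$ the matrix $G(\cdot,t)$ is holomorphic at infinity,
$G(\infty,t)=I$, and $\norm{G(\lambda,t)}\le|o_2(\lambda)|$ in $\C_+$.
\end{lemma}

\begin{proof}
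From \eqref{G} we have $i\partial_tG=\tilde HG-GH$. Subtracting
$\lambda(\tilde LG-GL)=0$ we obtain
\begin{equation}\label{Geq}
i\partial_tG=(\tilde H-\lambda\tilde L)\,G-G\,(H-\lambda L).
\end{equation}
The matrix $H-\lambda L$ is holomorphic in $\hat\C\setminus\cI$. Its value at
infinity is $j\sigma_3$, where $j:=g\int_\cI S_{11}\dd\eps$. Since
$P=1-2j/\lambda+O(\lambda^{-2})$, the number $j$ is the same for $S$ and
$\tilde S$. Thus \eqref{Geq} is a linear equation whose coefficients and datum
are holomorphic at infinity, where it reduces to $i\partial_tG=j[\sigma_3,G]$
with datum $I$. This proves the first two claims.

Now $G/o_2$ is bounded near infinity. It is also bounded on bounded subsets of
$\C_+$, because $U$ and $\tilde U$ are entire. Hence $G(\cdot,t)\in\Sm$. On
$\R$ the transfer matrices are unitary, so there $\norm G=\norm T=|o_2|$. The
last claim follows from (F2).
\end{proof}

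\begin{proposition}\label{Glimit}
As $t\to+\infty$, $G(\cdot,t)\to I$ locally uniformly in
$\hat\C\setminus\cI$, and
\[
Z(x,t):=\tilde U(x,t)\,\Omega(x)\,U(x,t)^{-1}\to I\qquad\text{in }L^2(\cI).
\]
\end{proposition}

\begin{proof}
A matrix in $SL(2,\C)$ has the same norm as its inverse. So Lemma
\ref{Gbound}, \eqref{o2} and \eqref{Gprop} show that the $G(\cdot,t)$ form a
normal family in $\hat\C\setminus\cI$. Let $t_n\to+\infty$ be a sequence along
which they converge, and call $G_\infty$ the limit. It is enough to prove both
claims along this sequence. We have $G_\infty(\infty)=I$, $\det G_\infty=1$
and $\norm{G_\infty}\le|o_2|$ in $\C_+$. By (F3),
\begin{equation}\label{w1}
G(\cdot,t_n)/o_2\to G_\infty/o_2\qquad\text{weak-$*$ in }L^\infty(\R).
\end{equation}

Let $e_{kl}$ be the matrix units, and define on $\cO$ the holomorphic
functions
\[
K_{kl}(\lambda,t):=\frac{1}{o_2\,o_1^2}\;
G\,U(\rho-L_0)\,e_{kl}\,(\rho+L_0)U^{-1}.
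\]
Since $L_0$ is traceless and $\det U=1$, the matrix $(\rho+L_0)U^{-1}$ is the
adjugate of $U(\rho-L_0)$, and therefore has the same norm. Lemma \ref{Gbound}
and \eqref{decayO} give $\norm{K_{kl}}\le e^{-2th}$. As $h>0$ on $\cO$, Lemma
\ref{weaklemma} yields
\begin{equation}\label{w2}
K_{kl}(\cdot,t_n)\to0\qquad\text{weak-$*$ in }L^\infty(\R).
\end{equation}
On the real axis $\Omega=G_0(I-N)$. Using the second identity in \eqref{T} we
get
\begin{equation}\label{GZ}
G-Z=G\,UNU^{-1}=\sum_{k,l}c_{kl}K_{kl},\qquad
c_{kl}:=\frac{o_2\,o_1^2\,N_{kl}}{4P}.
\end{equation}
The coefficients $c_{kl}$ are finite almost everywhere and do not depend on
time. Let $A_r$ be the set of the $x\in[-r,r]$ at which $|o_2|$ and all the
$|c_{kl}|$ are at most $r$. These sets exhaust $\R$ up to a null set, and by
\eqref{w1}--\eqref{GZ}
\begin{equation}\label{w3}
Z(\cdot,t_n)\rightharpoonup G_\infty\qquad\text{weakly in }L^2(A_r).
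\end{equation}

Now $Z$ is unitary, so $\norm{G_\infty}\le1$ almost everywhere on $\R$. By
(F2) the same bound holds in $\C_+$. A matrix with determinant one and norm at
most one is unitary. Thus $G_\infty^*=G_\infty^{-1}$ is both antiholomorphic
and holomorphic in $\C_+$. It follows that $G_\infty$ is constant, and so
$G_\infty=I$.

Finally $\norm{Z-I}^2\le4-2\Re\Tr Z$. By \eqref{w3} the integral of the right
hand side over $A_r$ tends to zero. Since $Z$ is bounded,
$Z(\cdot,t_n)\to I$ in $L^2(\cI)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{scattering}]
By \eqref{Gprop} and Proposition \ref{Glimit}, $L-\tilde L=L-GLG^{-1}$ tends
to zero uniformly on the circle $|\lambda|=\Lambda$. Taking Laurent
coefficients we get
\[
\int_\cI\eps^k\bigl(S(\eps,t)-\tilde S(\eps,t)\bigr)\dd\eps\to0,\qquad
k=0,1,2,\dots
\]
The case $k=0$ gives $\Delta-\tilde\Delta\to0$. As $S-\tilde S$ is bounded in
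$L^p$ and polynomials are dense in the dual space, \eqref{weak} follows. The
difference in \eqref{strong} equals $S-ZSZ^{-1}$, whose norm at $\eps$ is at
most $2\norm{Z-I}\norm{S_0(\eps)}$. Since $Z\to I$ in measure, \eqref{strong}
follows by dominated convergence.
\end{proof}

\section{Data of finite type}\label{finite}

\begin{proof}[Proof of Theorem \ref{fewspin}]
The polynomial $R$ is the product of the Blaschke factor of $P$ and of the
outer function $\prod_j(\lambda-\bar\lambda_j)^2$. So, by hypothesis, $P/R$ is
outer. Let $\varphi$ be its square root in $\C_+$, normalized by
$\lambda^m\varphi\to1$ at infinity, and put
\[
X(\lambda,t):=\tilde L(\lambda,t)/\varphi(\lambda).
\]
Then $X(\cdot,t)\in\Sm$, $X^2=RI$ and $i\partial_tX=[\tilde H,X]$.

For almost every real $x$ the matrix $X(x,t)$ is normal, because $\tilde S$ is
reflectionless. Its eigenvalues $\pm\sqrt{R(x)}$ are real. Hence it is
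Hermitian, with norm $\sqrt{R(x)}$. By (F2), $\norm X\le C|\lambda+i|^m$ in
$\C_+$. By (F3) the formula $X(\bar\lambda,t)=X(\lambda,t)^*$ extends $X$ to
an entire function. Liouville's theorem shows that $X$ is a polynomial with
coefficients in $\mathfrak h$. The expansion of $\tilde L$ at infinity gives
\begin{equation}\label{X}
X=\lambda^m\sigma_3+O(\lambda^{m-1}),\qquad
X_{12}=\tilde\Delta\,\lambda^{m-1}+O(\lambda^{m-2}).
\end{equation}
Define $S_k(t)\in\mathfrak h$ by the partial fraction decomposition
\[
\frac{X(\lambda,t)}{\prod_k(\lambda-\eps_k)}
=\sigma_3+g\sum_{k=1}^m\frac{S_k(t)}{\eps_k-\lambda}.
\]
Each $S_k(t)$ is a constant real multiple of $X(\eps_k,t)$, so it solves the
first equation in \eqref{mspin}. The second one follows from \eqref{X}, and
\eqref{curve} follows from $X^2=RI$.

If $m=0$, then $X=\sigma_3$ and $\tilde\Delta=0$. If $m=1$, then
$X=\tilde H-c\sigma_3$ with $c$ real, and
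$(\lambda-c)^2+|\tilde\Delta|^2=R$. Thus $c=\mu$ and $|\tilde\Delta|=\eta$.
The equation for $X$ becomes $i\partial_t\tilde\Delta=2\mu\tilde\Delta$, which
gives the last claim.
\end{proof}

\begin{proof}[Proof of Proposition \ref{type}]
(i) If $f$ is analytic near $[a,b]$ and $\lambda\in\C_+$ is close to this
interval, then
\[
\int_a^b\frac{f(\eps)}{\eps-\lambda}\dd\eps
=\int_a^b\frac{f(\eps)-f(\lambda)}{\eps-\lambda}\dd\eps
+f(\lambda)\log\frac{\lambda-b}{\lambda-a}.
\]
Hence, for $\lambda\in\C_+$ near any real point $x_0$,
\[
P(\lambda)=\sum_{l=0}^2a_l(\lambda)\log^l(\lambda-x_0),
\]
with $a_l$ holomorphic at $x_0$ and not all identically zero. Let $k$ be the
smallest of their orders of vanishing at $x_0$. Then
\[
P(\lambda)=(\lambda-x_0)^k\bigl(q(\log(\lambda-x_0))+o(1)\bigr)
\]
for a nonzero polynomial $q$, and therefore $|P|\ge c|\lambda-x_0|^k$ near
$x_0$. Cover $[-\Lambda,\Lambda]$ by finitely many such neighbourhoods, with
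centres $x_l$ and exponents $k_l$. It follows that $P$ has finitely many
roots. Moreover, if $B$ is their Blaschke product, the function
\[
\frac BP\prod_l\Bigl(\frac{\lambda-x_l}{\lambda+i}\Bigr)^{k_l}
\]
is bounded in $\C_+$. The product over $l$ is outer, so both $B/P$ and $P/B$
are in $\Sm$. This means that $P/B$ is outer.

(ii) We use the averaging argument behind Frostman's theorem, cf.\
\cite{Rud}. Write $P_g$ for $P$ and transplant it to the unit disc. For fixed
$\lambda$, $P_g(\lambda)/g^2$ is a monic quadratic polynomial in $1/g$. Hence,
for every compact interval $J\subset(0,\infty)$,
\[
\int_J\bigl(\log^-|P_g(\lambda)|\bigr)^2\dd g\le C_J
\]
with $C_J$ independent of $\lambda$. By the theorems of Fubini and Fatou, for
almost every $g$ there is a sequence $r_n\uparrow1$ such that the functions
$\log^-|P_g(r_ne^{i\theta})|$ are bounded in $L^2(\mathrm d\theta)$, and thus
uniformly integrable. Applying Vitali's theorem to $\log^-$ and Fatou's lemma
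to $\log^+$ we obtain
\[
\liminf_n\int_0^{2\pi}\log|P_g(r_ne^{i\theta})|\dd\theta
\ge\int_0^{2\pi}\log|P_g(e^{i\theta})|\dd\theta .
\]
By (F1), the singular measure of $P_g$ is zero.
\end{proof}

\section{On the decay of the order parameter}

The sufficiency in Theorem \ref{decay} rests on a one sided version of the
first trace formula of Zakharov and Shabat \cite{ZS}.

\begin{proof}[Proof of Theorem \ref{decay}]
Assume that $\Delta(t)\to0$ and fix $\lambda\in\C_+$. By Lemma \ref{lax},
$i\partial_tL_{12}=2\lambda L_{12}-2\Delta L_{11}$. Since $L(\lambda,t)$ is
bounded in time,
\[
L_{12}(\lambda,t)=-2i\int_t^\infty e^{2i\lambda(s-t)}
\Delta(s)L_{11}(\lambda,s)\dd s\to0 .
\]
Hence $L_{11}(\lambda,t)^2\to P(\lambda)$. By Montel's theorem $P$ is the
square of a holomorphic function in $\C_+$, so its roots have even
multiplicity.

Conversely, assume that all the multiplicities are even. Then $\rho_0$ extends
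to a holomorphic square root of $P$ in $\C_+$, which is in $\Sm$ by
\eqref{o1}. Let $\psi^0$ be the second column of $(\rho_0-L_0)/2$. It
satisfies $L_0\psi^0=-\rho_0\psi^0$. For $|\lambda|\ge\Lambda$ it is a
convergent power series in $1/\lambda$ with constant term $(0,1)^T$. Let $o_3$
be an outer function with $|o_3|=\norm{\psi^0}$ on $\R$. The even part of
$\log\norm{\psi^0(x)}$ is locally integrable and is $O(x^{-2})$ at infinity.
So the Poisson formula gives $\log|o_3(iy)|\le C/y$.

For fixed $t>0$ put $\Psi:=e^{-i\lambda t}U(\lambda,t)\psi^0$. By Lemma
\ref{large}, $\Psi$ is bounded near infinity. Thus $\Psi/o_1$ is bounded in
$\C_+$ and $\Psi\in\Sm$. On $\R$ one has $\norm\Psi=\norm{\psi^0}$, and
therefore $\norm\Psi\le|o_3|$ in $\C_+$. Evaluating \eqref{psi} at
$\lambda=iy$ we get
\[
\log|\psi^0_2(iy)|+\frac1{2y}\int_0^t|\Delta|^2\dd s+O(ty^{-2})\le\frac Cy .
\]
The first term is $O(1/y)$ and does not depend on $t$. Multiplying by $y$ and
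letting $y\to\infty$ we bound $\int_0^t|\Delta|^2$ uniformly in $t$. Since
$\dot\Delta$ is bounded, $\Delta(t)\to0$.
\end{proof}

\section{The roots after a change of the coupling}

In this section $S_0$ is the state \eqref{ground}. It is of finite type by
Proposition \ref{type}, so we have to count the roots. Put $\varrho:=1/(2E)$
on $\cI$, $\varrho:=0$ elsewhere, and
$\mathcal C(\lambda):=\int\varrho(\eps)(\eps-\lambda)^{-1}\dd\eps$. Then
\[
L_0=-g\begin{pmatrix}\beta+\lambda\mathcal C&\Delta_0\mathcal C\\
\Delta_0\mathcal C&-\beta-\lambda\mathcal C\end{pmatrix}.
\]
As in \cite{BL,YD}, the determinant splits:
\[
P=g^2F_+F_-,\qquad F_\pm:=\beta+(\lambda\pm i\Delta_0)\,\mathcal C(\lambda).
\]

\begin{lemma}\label{count}
The function $F_\pm$ has no zeros in $\C_+$ if $\beta<\pm\pi/2$. If
$\beta>\pm\pi/2$ it has exactly one, which is simple and purely imaginary.
\end{lemma}

\begin{proof}
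One has $F_\pm(-\bar\lambda)=\overline{F_\pm(\lambda)}$ and
$F_\pm(\infty)=-1/g$. The functions $F_\pm$ are continuous up to the real
axis, except at the endpoints of $\cI$. There $\Re F_\pm\to-\infty$, because
$\mathcal C=\varrho(D)\log|\lambda-D|+O(1)$ near $D$.

Put $\Phi:=1/g_0$, so that $D=\Delta_0\sinh\Phi$ and $\beta<\Phi$. For
$x=\Delta_0\sinh\phi>0$, $x\ne D$, the substitution $\eps=\Delta_0\sinh s$
gives
\[
\mathcal C(x)=-\frac{\ell(\phi)}{2E(x)}+i\pi\varrho(x),\qquad
\ell(\phi):=\log\frac{\sinh(\Phi+\phi)}{|\sinh(\Phi-\phi)|}>0 .
\]
Therefore
\[
F_\pm(0)=\beta\mp\frac\pi2,\qquad
\Im F_\pm(x)=\pi x\varrho(x)\mp\frac{\Delta_0\,\ell(\phi)}{2E(x)} .
\]
We claim that $F_\pm(x)\notin[0,\infty)$ for $x>0$, and so by symmetry for
$x\neq0$. For $F_-$ the imaginary part is positive. Suppose that
$F_+(x)\in[0,\infty)$. The vanishing of the imaginary part means that $x<D$
and $\ell(\phi)=\pi\sinh\phi$, and then $F_+(x)=\beta-\frac\pi2\cosh\phi$.
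Thus $\frac\pi2\cosh\phi\le\beta<\Phi$, and
\[
\Phi-\phi>\tfrac32\bigl(1+\tfrac12\phi^2\bigr)-\phi>1 .
\]
For $0\le s\le\phi$ we get
$\ell'(s)=\coth(\Phi+s)+\coth(\Phi-s)\le2\coth1<\pi$. Hence
$\ell(\phi)<\pi\sinh\phi$, a contradiction.

Now apply the argument principle to a large half disc, indented at the
endpoints of $\cI$. The image of its boundary can meet $[0,\infty)$ only at
$\lambda=0$. If $F_\pm(0)<0$ the winding number is zero. Let $F_\pm(0)>0$.
Then $\Im F_\pm(x)$ has the sign of $x$ for small $x$; for $F_+$ this follows
from $\Phi>\pi/2$, which gives $\ell'(0)<\pi$. So the winding number is one.
By symmetry the unique zero is purely imaginary.
\end{proof}

\begin{proof}[Proof of Corollary \ref{phases}]
Equation \eqref{eta} is $F_\pm(i\eta_\pm)=0$. Lemma \ref{count} gives the
first claim, and shows that $m=0,1,2$ in the three cases. Cases I and II
follow from Theorem \ref{fewspin}.

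In case III we have $\eta_+\ne\eta_-$, because
$F_+-F_-=2i\Delta_0\mathcal C$ and $\Im\mathcal C>0$ in $\C_+$. Write the
entries of the polynomial \eqref{X} as $X_{11}=\lambda^2+a_1\lambda+a_0$ and
$X_{12}=z\lambda+b_0$, with $z=\tilde\Delta$. They satisfy
\[
X_{11}^2+X_{12}X_{21}=(\lambda^2+\eta_+^2)(\lambda^2+\eta_-^2),\qquad
i\partial_tX_{12}=2\lambda X_{12}-2zX_{11}.
\]
Comparing coefficients we find $a_1=0$, $2a_0=\eta_+^2+\eta_-^2-|z|^2$,
$b_0=i\dot z/2$, and then
\begin{gather*}
\Im(\bar z\dot z)=0,\qquad \ddot z=2z\,(\eta_+^2+\eta_-^2-|z|^2),\\
|\dot z|^2=\bigl((\eta_++\eta_-)^2-|z|^2\bigr)
\bigl(|z|^2-(\eta_+-\eta_-)^2\bigr).
\end{gather*}
By the last identity $z$ never vanishes, and by the first one its argument is
constant. The other two are the differential equation and the first integral
of $\alpha\dn(\alpha t,k)$, and they determine $|z|$ up to a translation of
time.
\end{proof}

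\appendix

\section{Smirnov class and spectral factorization}\label{app}

A function belongs to the Smirnov class $\Sm$ if it is a quotient $f_1/f_2$ of
bounded holomorphic functions on $\C_+$, with $f_2$ outer. This class is an
algebra which contains the polynomials and the Hardy spaces $H^p$. A vector or
a matrix is in $\Sm$ if its entries are. For (F1)--(F3) we refer to Chapters
II and III of \cite{Gar}; the matrix versions follow by taking matrix
elements.

\begin{itemize}
\item[(F1)] A nonzero $f\in\Sm$ has nontangential limits almost everywhere,
and $\log|f|\in L^1(\R,(1+x^2)^{-1}\mathrm dx)$. It is the product of a
Blaschke product, a singular inner function and an outer function, and it is
outer if and only if $1/f\in\Sm$. After transplanting to the disc, the mean of
$\log|f|$ on the circle of radius $r$ tends, as $r\uparrow1$, to the mean of
its boundary values minus the total mass of the singular measure. Every real
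function in $L^1(\R,(1+x^2)^{-1}\mathrm dx)$ is the boundary value of
$\log|o|$ for an outer function $o$, and $\log|o|$ is its Poisson integral.

\item[(F2)] (Smirnov, M.~Riesz.) Let $F\in\Sm$. If $o$ is outer and
$\norm F\le|o|$ almost everywhere on $\R$, then $\norm F\le|o|$ in $\C_+$. If
the boundary values of $F$ are in $L^p$, then $F\in H^p$. For $1<p<\infty$,
the formula
\[
F(\lambda)=\frac1\pi\int_\R\frac{A(\eps)}{\eps-\lambda}\dd\eps
\]
is a bijection from the Hermitian matrix functions $A\in L^p$ onto the matrix
functions $F\in H^p$, with inverse $A=\Im F$.

\item[(F3)] If a bounded sequence in $H^\infty$ converges pointwise in $\C_+$,
its boundary values converge weak-$*$ to those of the limit. Two bounded
holomorphic functions on the two halves of a disc centred on $\R$, whose
boundary values agree almost everywhere on the diameter, are restrictions of
one holomorphic function.

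\item[(F4)] (Plessner, Lusin-Privalov; see \cite[Chapter 8]{CL}.) Let $f$ be
meromorphic in $\C_+$. At almost every $x\in\R$, either $f$ has a finite
nontangential limit, or the image of every truncated cone with vertex $x$ is
dense in $\C$. If the nontangential limit is zero on a set of positive
measure, then $f\equiv0$.

\item[(F5)] (Wiener-Masani \cite{WM}.) Let $W$ be a measurable positive
definite matrix function on $\R$ with
$\log\norm{W^{\pm1}}\in L^1(\R,(1+x^2)^{-1}\mathrm dx)$. Then $W=G^*G$ almost
everywhere, for some $G$ with $G,G^{-1}\in\Sm$.
\end{itemize}

The last theorem is usually stated on the circle, for $W$ and $\log\det W$
integrable, and gives a factor in $H^2$ with outer determinant. To obtain
(F5), apply it to $W/\norm W$ (transposed, if the order of the factors has to
be reversed) and multiply the factor by a scalar outer function of modulus
$\norm W^{1/2}$.

\end{document}
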